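\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{Theorem}[subsubsection]{Theorem}
\newtheorem{Lemma}[subsubsection]{Lemma}
\newtheorem{Proposition}[subsubsection]{Proposition}
\newtheorem{Corollary}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[subsubsection]{Remark}
\def\Z{\mathbb{Z}}\def\F{\mathbb{F}}\def\G{\mathbb{G}}
\def\A{\mathcal{A}}\def\C{\mathcal{C}}\def\HH{\mathcal{H}}
\def\one{\mathbf{1}}\def\m{\mathfrak{m}}\def\H{\mathrm{H}}
\def\Ext{\mathrm{Ext}}\def\End{\mathrm{End}}\def\Map{\mathrm{Map}}\def\Hom{\mathrm{Hom}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{The telescope conjecture at height two\\ for infinite Galois extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $p$ be any prime and $E$ the Lubin-Tate theory of height two. The finite Galois extensions $E^{hU}$ of the $K(2)$-local sphere lift to the $T(2)$-local sphere. Passing to colimits, every closed subgroup $H$ of the Morava stabiliser group gives a $T(2)$-local ring $R_H$. We prove that $R_H$ is $K(2)$-local if and only if $H$ has infinite index. In particular, at height two, cyclotomic completion is $K(2)$-localisation. At the prime $2$, the spectra $E_C^{hG_{24}}\wedge A_1$ and $E_C^{h\mathbb{S}^1_C}\wedge A_1$ are colimits of finite Galois covers of the telescope of $A_1$.
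\end{abstract}

\tableofcontents

\section*{Introduction}

Chromatic homotopy theory attaches two periodic spectra to a finite $p$-local complex $X$ of type $n$. The telescope $v_n^{-1}X=L_{T(n)}X$ is the one whose homotopy classes give infinite families in the stable stems. The localisation $L_{K(n)}X$ is the one that can be computed, by descent from Lubin-Tate theory. Ravenel's telescope conjecture asserted that the two agree, and this holds for $n=1$ by work of Mahowald \cite{Mah81} and Miller \cite{Mil81}.

At height two and the prime $2$, a basic example is the Davis-Mahowald complex $A_1$ \cite{DM81}. Pham \cite{Pha18} computed $\pi_*(E_C^{hG_{24}}\wedge A_1)$ as part of the input to the duality spectral sequence of \cite{BG18}, which converges to $\pi_*(E_C^{h\mathbb S^1_C}\wedge A_1)$. One of his motivations was to learn about the telescope of $A_1$. The expected link between these calculations and the telescope has since been broken.

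To describe how, recall that Carmeli, Schlank and Yanovski \cite{CSY24} constructed $(\Z/p^k)^\times$-Galois extensions $S_{T(n)}[\omega_{p^k}]$ of the $T(n)$-local sphere, with colimit $S_{T(n)}[\omega_{p^\infty}]$. A $T(n)$-local spectrum is \emph{cyclotomically complete} if it is local with respect to this colimit \cite{BCSY24}. All $K(n)$-local spectra are cyclotomically complete.

\begin{thm}[Burklund-Hahn-Levy-Schlank, \cite{BHLS23}]\label{BHLS}
For every prime and every $n\geq2$, some $T(n)$-local spectrum is not cyclotomically complete. In particular, the telescope conjecture is false.
\end{thm}

This exhibits one obstruction to the telescope conjecture, and leaves open the question of \cite{BCSY24} whether there is any other: is every cyclotomically complete spectrum $K(n)$-local? We answer it at height two, as a case of a more general result.

Let $\G$ be the extended Morava stabiliser group of height two. For each open subgroup $U$, the extension $E^{hU}$ lifts to a finite extension $R_U$ of the $T(2)$-local sphere (Theorem \ref{lift}). For a closed subgroup $H$, let $R_H$ be the $T(2)$-local colimit of the $R_U$ over the open subgroups $U\supset H$. Then $L_{K(2)}R_H\simeq E^{hH}$. Here are the main results. They hold at every prime.

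\begin{thm}\label{main}
The map $R_H\to E^{hH}$ is an equivalence if and only if $H$ has infinite index in $\G$. In that case, every $T(2)$-local $R_H$-module is $K(2)$-local.
\end{thm}

\begin{thm}\label{cyc}
The ring $S_{T(2)}[\omega_{p^\infty}]$ is $K(2)$-local. A $T(2)$-local spectrum is $K(2)$-local if and only if it is cyclotomically complete.
\end{thm}

\begin{thm}\label{fib}
There are invertible $T(2)$-local spectra $P_k$, the Thom spectra of the standard characters of the layers of the cyclotomic $\Z_p$-extension, and a $T(2)$-local cofiber sequence
$$\colim_k P_k\longrightarrow L_{T(2)}S^0\longrightarrow L_{K(2)}S^0$$
in which the first map is given by Euler classes.
\end{thm}

The ``only if'' half of Theorem \ref{main} follows from Theorem \ref{BHLS}; the content is the other half. It gives the calculations of \cite{Pha18} a telescopic meaning (Corollary \ref{A1}), and it proves the height two telescope conjecture for the algebraic $K$-theory of $KU_p$-algebras at odd primes (Corollary \ref{Kth}). We do not compute the homotopy groups of the telescope itself, and we prove nothing at heights above two.

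The proof rests on a count. Let $U$ be a deep congruence subgroup of $\G$, so that $\H^1(U,\F_p)$ has dimension four. The ring $R_U$ is closely related to one of Ravenel's spectra $T_m$, and for reasons of degree \emph{three} of these four classes exist in the homotopy of $T_m$, suitably reduced. If $H$ has dimension at most three, the level can be chosen so that these three classes span $\H^1(H\cap U,\F_p)$. Their $d_2$-differentials then form a system of parameters for the cohomology of the finite group $H/(H\cap U)$, at least when $H$ is small. This forces a horizontal vanishing line which does not depend on $U$, and so survives passage to the colimit.

The three classes are those which persist in the conjectural description of telescopic homotopy by Mahowald, Ravenel and Shick \cite{MRS01}; the fourth is conjectured there to support a differential. That conjecture, and its analogue in \cite{BBBCX21}, suggested the argument, but we use neither. The lifting of abelian Galois extensions is due to \cite{CSY24}. To our knowledge, a lifting of all Galois extensions has been announced by Burklund, Clausen and Levy. We claim no priority for Theorem \ref{lift} or for the descent statement behind it, and we prove what we need.

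Section \ref{S1} collects background. In Section \ref{S2} we construct the low-degree classes in the homotopy of $T_m$. In Section \ref{S3} we show that the spectra $X(N)$ satisfy $T(2)$-local descent. In Section \ref{S4} we construct the rings $R_U$ and transport the three classes to them. In Section \ref{S5} we study the homotopy fixed point spectral sequence and prove the theorems.

\medskip\noindent
\textbf{Convention and Notation.} Spectra are $p$-local, and $\H_*$ is mod $p$ homology. We write $\C$ for the category of $T(2)$-local spectra, $\otimes$ for its tensor product and $\one$ for its unit. A spectrum appearing in a $\otimes$-product is understood to be $T(2)$-localised. We abbreviate $L_{K(2)}$ to $L_K$. A map between spectra under $S^0$ is \emph{unital} if it preserves the maps from $S^0$ up to homotopy.

\section{Recollection on chromatic homotopy theory}\label{S1}

\subsection{Lubin-Tate theory}

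Let $E$ be the Lubin-Tate theory of the Honda formal group law of height two over $\F_{p^2}$. Let $\m\subset E_0$ be the maximal ideal and $K=E/\m$, so that $K_*=\F_{p^2}[u^{\pm1}]$. We write $E_*W=\pi_*L_K(E\wedge W)$.

The endomorphism ring $\mathcal O$ of the formal group law is the maximal order in the quaternion division algebra over $\mathbb Q_p$. It has a uniformiser $\Pi$ with $\Pi^2=p$, and $\G=\mathcal O^\times\rtimes\mathrm{Gal}(\F_{p^2}/\F_p)$. The groups $U_j=1+\Pi^j\mathcal O$ are open and normal in $\G$, and their elements are power series congruent to $x$ modulo $x^{p^j}$. By \cite{DH04,Rog08}, $E^{hU_j}$ is a $\G/U_j$-Galois extension of $L_KS^0$, with $E_*E^{hU_j}=\Map(\G/U_j,E_*)$. For $H$ closed, $E^{hH}=L_K\colim_jE^{hHU_j}$.

For $g\in U_{m+1}$ we write
\begin{equation}\label{digits}
g\equiv1+a(g)\Pi^{m+1}+b(g)\Pi^{m+2}\pmod{\Pi^{m+3}},\qquad a(g),b(g)\in\F_{p^2}.
\end{equation}
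Modulo $\m$ and up to powers of $u$, the elements $t_{m+1},t_{m+2}\in BP_*BP$ restrict to the functions $a,b$ on $U_{m+1}$, and $t_1,\dots,t_m$ restrict to zero.

A class $h\in\pi_kZ$ with trivial Hurewicz image in $E_kZ$ has an invariant $e(h)\in\H^1(\G,E_{k+1}Z)$. It classifies the $E$-homology of the cofiber of $h$, and it detects $h$ in filtration one of the homotopy fixed point spectral sequence.

\subsection{The telescopic category}

We say that $W\in\C$ has \emph{bounded torsion} if it is a retract of $F\otimes W'$ for some finite spectrum $F$ of type two. Smashing such a $W$ with any spectrum gives a $T(2)$-local spectrum. We use the following standard facts. The first three are consequences of the nilpotence, periodicity, thick subcategory and smash product theorems \cite{DHS88,HS98,Rav92}, and of Morava's change of rings theorem.

\begin{itemize}
\item[(F1)] For $F$ finite of type two, $F\otimes-$ is conservative and preserves limits and colimits. The compact objects of $\C$ are the retracts of such $F$, and any non-zero one generates them all as a thick subcategory. A self-map of a compact object which is zero on $K_*$ is nilpotent. An object $W$ is dualisable if and only if $F\otimes W$ is compact. A $K$-equivalence between dualisable objects is an equivalence.
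\item[(F2)] The functor $L_K$ is smashing on $\C$. If $W$ has bounded torsion, then $W\to L_KW$ is an $MU$-equivalence, and the primitives of $MU_*W$ map isomorphically to $(E_*W)^{\G}$.
\item[(F3)] A ring spectrum in $\C$ with trivial $K$-localisation is zero. In the homotopy of a ring spectrum of bounded torsion, finitely many elements with trivial $E$-Hurewicz image generate a nilpotent two-sided ideal. (This is the smash product form of the nilpotence theorem.)
\item[(F4)] Homotopy fixed points and homotopy orbits of finite groups agree in $\C$ \cite{Kuh04}. So such fixed points commute with colimits and with $\otimes$.
\item[(F5)] There is a tower of finite $\mathbb E_2$-rings $M_i$ of type two with $W\simeq\lim_iW\wedge M_i$ for all $W\in\C$. Indeed, let $J$ be the fiber of the unit of $\End(F)$, take $M_i=S^0/J^{\wedge i}$ for $i\geq3$, and apply \cite[Theorem 1.5]{Bur22}. We put $M=M_3$.
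\end{itemize}

\subsection{Ravenel's spectra and the complex $V$}

Let $X(N)$ be the Thom spectrum over $\Omega SU(N)$. These are $\mathbb E_2$-rings with colimit $MU$. We have $MU_*X(N)=MU_*[b_1,\dots,b_{N-1}]$, where the $b_j$ are the coefficients of a coordinate change modulo $x^{N+1}$. For $p^m\leq N<p^{m+1}$, Quillen's idempotent splits off from $X(N)$ a homotopy commutative ring spectrum $T_m$, usually written $T(m)$, with
$$BP_*T_m=BP_*[t_1,\dots,t_m]\subset BP_*BP.$$
The spectrum $X(N)$ is then a wedge of suspensions of $T_m$, indexed by the monomials in classes $x_j\in\pi_{2j}X(N)$ with $j<N$ and $j+1$ not a power of $p$. We choose the $x_j$ to map to zero in $BP_*$. See \cite[Section 6.5]{Rav86}.

Let $V$ be the Smith-Toda complex $V(1)$ if $p$ is odd, and any version of $A_1$ if $p=2$. Put $I_2=(p,v_1)$. Then $BP_*V$ is free over $BP_*/I_2$, on one generator of degree $0$ for odd $p$ and on generators of degrees $0,2$ for $p=2$. The module $\H^*V$ is free over the exterior algebra $E(Q_0,Q_1)$, and $Q_2$ acts trivially on it.

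\begin{Lemma}\label{unital}
For some $N_0\geq p$ there is a unital map $V\to X(N_0)\wedge\End(V)$.
\end{Lemma}
\begin{proof}
The homotopy of $MU\wedge V$ is even and free over $MU_*/I_2$. Hence each generator extends to a module map from $MU/I_2$, and $MU\wedge V$ is a wedge of suspensions of $MU/I_2$. The latter has a unital $MU$-linear multiplication \cite{Str99} and receives a unital map from $V$. So the unit map $S^0\wedge V\to MU\wedge V$ extends over $V\wedge V$. Take the adjoint and use that $V$ is finite.
\end{proof}

We fix such an $N_0$ and define the $\mathbb E_1$-ring
$$D=X(N_0)\otimes\End(V)\otimes M\in\C.$$
It receives unital maps from $V$, $M$ and $T_1$, and hence from any smash product of them. The ring $E_*D$ is a finitely generated $K_*$-algebra, so an open subgroup of $\G$ acts trivially on it. We write $s$ for the generator $t_1$ of $BP_*T_1$, and also for its image in $E_*D$, which is central.

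From now on, $m$ is a sufficiently large integer and $N=p^{m+1}-1$.

\section{Some homotopy classes of $T_m$}\label{S2}

\subsection{A range without differentials}

\begin{Lemma}\label{range}
Let $Z$ be connective, with $BP_*Z$ even and annihilated by $p$. In stems at most $2p^{m+2}-2$, the Adams-Novikov $\mathrm E_2$-term of $T_m\wedge Z$ vanishes in filtrations $\geq3$. In these stems every class is therefore a permanent cycle, and the odd homotopy groups are given by $\Ext^1$.
\end{Lemma}
\begin{proof}
By change of rings, the $\mathrm E_2$-term is the cohomology of $BP_*BP/(t_1,\dots,t_m)$ with coefficients in $BP_*Z$. Filter $BP_*Z$ by powers of $(v_1,v_2,\dots)$ and then by degree. This reduces us to the cohomology of the Hopf algebra $\F_p[t_{m+1},t_{m+2},\dots]$.

Put $\delta=|t_{m+1}|=2p^{m+1}-2$. The May $\mathrm E_1$-term is additively an exterior algebra on classes $h_{i,j}$ tensored with a polynomial algebra on classes $b_{i,j}$. The class $h_{m+1,0}$ has internal degree $\delta$, and all other generators have internal degree at least $p\delta$. So a class of filtration $\geq3$ lies in a stem at least $(p+1)\delta-3$, which exceeds $2p^{m+2}-2$. Finally, $d_2=0$ by evenness.
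\end{proof}

Let $\overline\Gamma=BP_*BP/I_2$. Recall the formulas of \cite[Section 4.3]{Rav86}:
$$\sum{}^F\Delta(t_i)=\sum{}^Ft_i\otimes t_j^{p^i},\qquad\sum{}^Ft_i\,\eta_R(v_j)^{p^i}\equiv\sum{}^Fv_it_j^{p^i}\pmod p.$$
Modulo $I_2$ the invariant differential of the formal group law is $dx$. So the law has the form $x+y+G(x^p,y^p)$, where the coefficients of $G$ lie in $(v_2,v_3,\dots)$. Since $|v_2|+p|t_{m+1}|>|t_{m+2}|$, comparing degrees gives the following two facts.

First, the pair
$$\mathsf A=\F_p[v_2,\dots,v_{m+2}],\qquad\Phi=\mathsf A[t_1,\dots,t_m]$$
is a sub-Hopf algebroid of $(BP_*/I_2,\overline\Gamma)$. Second, modulo $\Phi\otimes_{\mathsf A}\Phi$, with $q=p^{m+1}$,
\begin{equation}\label{coprod}
\begin{aligned}
\Delta t_{m+1}&\equiv t_{m+1}\otimes1+1\otimes t_{m+1},\\
\Delta t_{m+2}&\equiv t_{m+2}\otimes1+1\otimes t_{m+2}+t_1\otimes t_{m+1}^p+t_{m+1}\otimes t_1^q.
\end{aligned}
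\end{equation}

\begin{Corollary}\label{vs}
There are classes $v_{m+1},v_{m+2}\in\pi_*(T_m\wedge V)$ with Hurewicz images $\eta_R(v_{m+1})\cdot1$ and $\eta_R(v_{m+2})\cdot1$.
\end{Corollary}
\begin{proof}
These elements lie in $\Phi\subset BP_*T_m/I_2$ and are primitive. Apply Lemma \ref{range}.
\end{proof}

\subsection{Three primitive classes}

\begin{Proposition}\label{three}
There are classes $h_1,h_2,h_3\in\pi_*(T_m\wedge T_1\wedge V)$ of odd degree with the following properties.
\begin{itemize}
\item[(i)] The two unit maps $T_m\to T_m\wedge T_m$ send $h_i$ to the same element of $\pi_*(T_m\wedge T_m\wedge T_1\wedge V)$.
\item[(ii)] Up to signs and powers of $u$, the restrictions of $e(h_1),e(h_2),e(h_3)$ to $U_{m+1}$ are the homomorphisms
$$a,\qquad a^p,\qquad b+s^qa-sa^p,$$
multiplied by the unit.
\end{itemize}
\end{Proposition}
\begin{proof}
The class $s$ has coaction $t_1\otimes1+1\otimes s$. In the normalised cobar complex of $\overline\Gamma$ with coefficients in $BP_*T_1/I_2$, consider the $1$-cochains
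$$c_1=t_{m+1}\otimes1,\qquad c_2=t_{m+1}^p\otimes1,$$
$$c_3=t_{m+2}\otimes1+t_{m+1}\otimes s^q-t_{m+1}^p\otimes s-t_1t_{m+1}^p\otimes1.$$
Each $dc_i$ lies in the subcomplex $C^*(\Phi;\mathsf A[s])$. For $c_1$ and $c_2$ this is immediate from (\ref{coprod}). Modulo that subcomplex, the four terms of $c_3$ contribute
$$-t_1|t_{m+1}^p-t_{m+1}|t_1^q,\qquad t_{m+1}|t_1^q,\qquad-t_{m+1}^p|t_1,\qquad t_1|t_{m+1}^p+t_{m+1}^p|t_1,$$
and these sum to zero.

The $\Phi$-comodule $\Phi\otimes_{\mathsf A}\mathsf A[s]$ is extended, so it has no higher cohomology. Hence the image of the cocycle $dc_i$ in its cobar complex is $d\gamma_i$, for some normalised $1$-cochain $\gamma_i$. Then $c_i-\gamma_i$ is a cocycle for $BP_*(T_m\wedge T_1)/I_2$, of internal degree at most $2p^{m+2}-2$. By Lemma \ref{range} its image in the cobar complex of $T_m\wedge T_1\wedge V$ detects a class $h_i$.

The difference of the two images of $h_i$ in (i) is detected by the difference of the two images of $\gamma_i$. This is a $1$-cocycle over $\Phi$ with values in the extended comodule $\Phi\otimes\Phi\otimes\mathsf A[s]$, and so it is a coboundary. Now (i) follows from Lemma \ref{range}, applied to $Z=T_m\wedge T_1\wedge V$.

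On $U_{m+1}$ the functions $t_1,\dots,t_m$ vanish modulo $\m$. Hence so does $\gamma_i$, and (ii) is read off from $c_i$.
\end{proof}

\section{Descent along the spectra $X(N)$}\label{S3}

\subsection{Margolis homology and compactness}

Write $\HH_*(Z)$ for the homology of $\H_*Z$ with respect to $Q_2$. We need a compactness criterion. Its proof is a variant of the vanishing line arguments of \cite{HS98,MS95}.

There is a finite connective complex $F'$ with even cells whose cohomology is free over $\A(2)/\!/E(Q_0,Q_1,Q_2)$. For $p=2$ one can take the complex $DA(1)$. In general one applies Smith's construction \cite[Appendix C]{Rav92} to a large projective space. Put $F=F'\wedge V$. As an $\A(2)$-module, $\H^*F$ is a sum of suspensions of $\A(2)/\!/E(Q_2)$. The complex $F$ is strongly of type two in the sense of \cite[Chapter 6]{Rav92}. The construction given there produces a $v_2$-self map $v$ of $F$ of degree $r|v_2|$ and Adams filtration at least $r$, for some $r>0$.

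\begin{Lemma}\label{tower}
Let $\{Z_d\}$ be a tower of bounded below spectra of finite type. Suppose that for each $d$, some map $Z_{d'}\to Z_d$ is zero on $\HH_i$ for all $i\leq0$. Then for each $d$ there are $d'$ and $k_0$ with the following property: the map $F\wedge Z_{d'}\to F\wedge Z_d$ annihilates every class in a stem $k\geq k_0$ which has Adams filtration at least $k/|v_2|$.
\end{Lemma}
\begin{proof}
Let $B=\A_*\square_{\A(2)_*}\F_p$ and $\overline B=B/\F_p$. The comodule $\overline B$ is concentrated in degrees greater than $|Q_2|=|v_2|+1$. Resolve $\F_p$ by the comodules $B\otimes\overline B^{\otimes j}$ and change rings twice. We obtain a spectral sequence, natural in $Z$,
$$\Ext^{\sigma-j,t}_{E(Q_2)_*}\big(B_0\otimes\overline B^{\otimes j}\otimes\H_*Z\big)\Longrightarrow\Ext^{\sigma,t}_{\A_*}\big(\H_*(F\wedge Z)\big),$$
where $B_0$ is a fixed trivial comodule in non-negative degrees.

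Put $\epsilon=t-\sigma|Q_2|$, and suppose that $Z$ is $c$-connective with $c\leq0$. The $j$-th term vanishes unless $\epsilon\geq j+c$. If $j<\sigma$, that term is a Margolis homology group. By the K\"unneth formula it is naturally a sum of groups $\HH_i(Z)$ with $i\leq\epsilon-j$.

It follows that the abutment vanishes for $\epsilon<c$. It also follows that, for $\epsilon\leq0$ and $\sigma$ large, a map which is zero on $\HH_{\leq0}$ raises the filtration by $j$. A composite of $1-c$ such maps ending at $Z$ is thus zero on $\Ext^{\sigma,t}$, for $\epsilon\leq0$ and $\sigma$ large.

A class in stem $k$ and Adams filtration $\sigma\geq k/|v_2|$ has $\epsilon=k-\sigma|v_2|\leq0$. So for each $d$, some map $Z_{d'}\to Z_d$ raises the Adams filtration of all such classes, once $k$ is large. If $Z_d$ is $c$-connective, a composite of $1-c$ maps of this second kind carries them to the region $\epsilon<c$. There they vanish, since the Adams spectral sequence converges.
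\end{proof}

\begin{Proposition}\label{compact}
Let $Z$ be connective of finite type, with $\HH_*(Z)$ finite dimensional. Then $Z\otimes F$ is compact in $\C$.
\end{Proposition}
\begin{proof}
Suppose that $\HH_i(Z)=0$ for $i>n$. Let $f\colon Z\to C$ be a map to an $(n+\dim F+1)$-connective spectrum of finite type. We claim that $f\wedge v^{-1}F$ is phantom.

Let $Z^{(d)}$ be the skeleta of $Z$, and put $Z_d=(Z^{(d)}\wedge F)^\vee\wedge C$, where $\vee$ denotes the Spanier-Whitehead dual. The groups $\HH_{\leq0}(Z_d)$ involve only the duals of the groups $\HH_i(Z^{(d)})$ with $i>n$. These die in a later skeleton, so Lemma \ref{tower} applies. The restrictions of $f\wedge v^l$ form a compatible family in the groups $\pi_{lr|v_2|}(F\wedge Z_d)$, of Adams filtration at least $lr$. Hence, for each $d$, the restriction to $Z^{(d)}\wedge F$ is null when $l$ is large. This proves the claim.

The quotient $Z/Z^{(d)}$ again has finite dimensional Margolis homology. So we can choose $d<d'$ such that both maps in
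$$Z\to Z/Z^{(d)}\to Z/Z^{(d')}$$
become phantom after smashing with $v^{-1}F$. A composite of two phantom maps is null \cite{CS98}. Therefore $Z\wedge v^{-1}F$ is a retract of $Z^{(d')}\wedge v^{-1}F$.
\end{proof}

\subsection{A compact $X(N)$-module}

Put $X=X(N)$. The left $X$-modules form a monoidal category. Lemma \ref{unital} gives an $X$-linear unital map $X\wedge V\to X\wedge\End(V)$. Through it, the classes of Corollary \ref{vs} define $X$-linear self-maps $v_{m+1},v_{m+2}$ of $X\wedge V$. In $BP$-homology these are multiplication by $\eta_R(v_{m+1})$ and $\eta_R(v_{m+2})$. The classes $v_3,\dots,v_m$ already lie in $\pi_*T_m$.

Let $Y$ be the tensor product over $X$ of the modules
$$X/x_j\ \ (\text{all }j),\qquad X/v_i\ \ (3\leq i\leq m),\qquad(X\wedge V)/v_{m+1},\qquad(X\wedge V)/v_{m+2}.$$
The bottom cells give a map $X\wedge V\wedge V\to Y$.

\begin{Lemma}\label{Y}
\begin{itemize}
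\item[(i)] The Margolis homology $\HH_*(Y)$ is finite dimensional.
\item[(ii)] We have $K_*Y\cong\Sigma\otimes_{\F_{p^2}}K_*(V\wedge V)$ as $K_0X$-modules. Here $\Sigma$ is a non-zero quotient of $K_0X$ by a $\G$-stable ideal, and it is a finite product of copies of $\F_{p^2}$.
\end{itemize}
\end{Lemma}
\begin{proof}
Killing the $x_j$ replaces the homology of $X$ by that of $T_m$. Each of the remaining self-maps $v_{i+2}$, for $1\leq i\leq m$, is zero in mod $p$ homology. In $k(2)_*T_m=\F_p[v_2][t_1,\dots,t_m]$ we have
$$\eta_R(v_{i+2})\equiv v_2t_i^{p^2}\pmod{v_2^2}.$$
Since $Q_2$ is the Bockstein of $v_2$, the homology of the cofiber of $v_{i+2}$, with the differential $Q_2$, is the Koszul complex of $t_i^{p^2}$ over $\H_*X$. For $i=m-1,m$ it is also tensored with $\H_*V$. These complexes are free over $\H_*X$, and $Q_2$ is a derivation. The K\"unneth formula gives
$$\HH_*(Y)\cong\F_p[t_1,\dots,t_m]/(t_1^{p^2},\dots,t_m^{p^2})\otimes\H_*(V\wedge V).$$

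In $K_*T_m$, the element $\eta_R(v_{i+2})$ is congruent to $v_2t_i^{p^2}-v_2^{p^i}t_i$ modulo the preceding ones \cite[Section 6.1]{Rav86}. So these elements form a regular sequence, and
$$\Sigma=\F_{p^2}[t_1,\dots,t_m]/(t_i^{p^2}-t_i).$$
The ideal is $\G$-stable because it is generated by invariant elements.
\end{proof}

\begin{Theorem}\label{desc}
For every $N'$, each object of $\C$ of bounded torsion lies in the thick tensor ideal generated by $X(N')$. In particular, the functors $X(N')\otimes-$ and $D\otimes-$ are conservative.
\end{Theorem}
\begin{proof}
Choose $m$ with $N\geq N'$. By Proposition \ref{compact} and Lemma \ref{Y}, the $X(N')$-module $Y\otimes F$ is compact and non-zero. Apply (F1).
\end{proof}

It follows that the $X(N')$-based Adams spectral sequence of an object of bounded torsion converges, with a horizontal vanishing line at a finite page \cite[Section 3]{Mat16}.

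\begin{Corollary}\label{power}
Let $C\in\C$ be a homotopy commutative ring spectrum of bounded torsion. Every even-dimensional element of $(E_*C)^\G$ has a $p$-power which is a Hurewicz image.
\end{Corollary}
\begin{proof}
By (F2), the element comes from a primitive $x\in MU_*C$. This in turn comes from a primitive in $X(N')_*C$ for some $N'$. The $X(N')$-based Adams spectral sequence is multiplicative, $x$ is central in it, and $p$ is nilpotent. By the Leibniz rule, any given number of pages is survived by a suitable $p$-power of $x$. The vanishing line finishes the proof.
\end{proof}

\begin{Corollary}\label{idem}
For an $\mathbb E_\infty$-ring $C\in\C$, the map $\pi_0C\to\pi_0L_KC$ is a bijection on idempotents.
\end{Corollary}
\begin{proof}
By (F3) and Corollary \ref{power}, the idempotents of $\pi_0(C\wedge M_i)$ correspond to those of $E_0(C\wedge M_i)^\G$. The same holds for $L_KC$, which has the same $E$-homology. Now pass to the limit using (F5). The $\lim^1$-term is a square-zero ideal, so it does not affect idempotents.
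\end{proof}

\section{Galois extensions of the telescopic sphere}\label{S4}

\subsection{Lifting the extensions $E^{hU}$}

\begin{Theorem}\label{lift}
Let $U=U_j$. There is a faithful $\G/U$-Galois extension $R_U$ of $\one$ with $L_KR_U\simeq E^{hU}$. For any finite Galois extension $R$ of $\one$ and any $\mathbb E_\infty$-ring $C\in\C$, the map
$$\Map(R,C)\to\Map(L_KR,L_KC)$$
between spaces of $\mathbb E_\infty$-maps is an equivalence.
\end{Theorem}
\begin{proof}
\textbf{An associative lift.} Let $P(n)$ be the Thom spectrum over $\Omega U(n)$, the periodic version of $X(n)$. These are $\mathbb E_2$-rings with colimit $MUP$. The cosimplicial ring
$$\pi_0(MUP^{\wedge\bullet+1})[v_2^{-1}]/I_2$$
presents the stack $[\mathrm{Spec}\,\F_{p^2}/\G]$ of formal groups of height exactly two. This stack has the finite \'etale $\G/U$-torsor $[\mathrm{Spec}\,\F_{p^2}/U]$. A torsor with its descent datum is finitely presented, so it is already defined with $P=P(n)$ in place of $MUP$, for some $n$.

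The rings $\pi_0(P^{\otimes\bullet+1})$ contain $v_2^{-1}$. They are derived $I_2$-complete, hence henselian along $I_2$. So the torsor lifts uniquely to them. By the theory of \'etale maps of quasi-commutative $\mathbb E_1$-rings \cite[Section 7.5.1]{Lur17}, it is realised by a cosimplicial $\mathbb E_1$-ring $\widetilde P^\bullet$ with an action of $\G/U$. This ring is finite \'etale and cartesian over $P^{\otimes\bullet+1}$. Put $R_U=\mathrm{Tot}\,\widetilde P^\bullet$.

The cosimplicial object $P\otimes\widetilde P^\bullet$ is split. By Theorem \ref{desc}, the Tot tower of $F\otimes\widetilde P^\bullet$ is therefore pro-constant. It follows that $P\otimes R_U\simeq\widetilde P^0$, which is a finite projective $P$-module.

Consider the natural map $\mathrm{map}(R_U,\one)\otimes W\to\mathrm{map}(R_U,W)$. On objects of bounded torsion, the functor $\mathrm{map}(R_U,-)$ is computed by a finite stage of the $P$-resolution, up to a natural retract. On $P$-modules it is $\mathrm{map}_P(\widetilde P^0,-)$. Thus $\mathrm{map}(F\otimes R_U,-)$ commutes with colimits, and by (F1) the natural map is an equivalence. So $R_U$ is dualisable.

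The cosimplicial ring $L_K(MUP^{\wedge\bullet+1}\wedge E^{hU})$ is the \'etale extension of $L_KMUP^{\wedge\bullet+1}$ given by the same torsor. It therefore receives a map from $\widetilde P^\bullet$. Totalising gives an equivariant $\mathbb E_1$-map $R_U\to E^{hU}$. This is an equivalence after tensoring with $MUP$, and hence a $K$-equivalence.

\textbf{Commutativity.} The bimodule map
$$R_U\otimes R_U\to\prod_{\G/U}R_U,\qquad x\otimes y\mapsto(x\cdot gy)_g,$$
is a $K$-equivalence of dualisable objects, hence an equivalence. So the multiplication has a bimodule section; that is, $R_U$ is separable. The centre of $R_U$ is then a retract of $R_U$, and its formation commutes with $L_K$. Since $E^{hU}$ is its own centre, (F1) shows that $R_U$ is too. In particular $R_U$ is homotopy commutative.

By a theorem of Ramzi \cite{Ram23}, a homotopy commutative separable algebra has a unique $\mathbb E_\infty$-structure, and $\mathbb E_\infty$-maps out of it are the same as homotopy ring maps. Thus $R_U$ is an $\mathbb E_\infty$-ring with an action of $\G/U$, and it lifts $E^{hU}$. It is faithful by (F1). The map $\one\to R_U^{h\G/U}$ is an equivalence, as one sees after tensoring with $R_U$.

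\textbf{Maps.} The space $\Map(R,C)$ is the set of idempotents $e\in\pi_0(R\otimes C)$ such that $C\to(R\otimes C)[e^{-1}]$ is an equivalence. The cofiber of this map is a dualisable $C$-module. By (F3), applied to its endomorphism ring, it vanishes if its $K$-localisation does. Now use Corollary \ref{idem}.
\end{proof}

By the last assertion, the $R_{U_j}$ form a $\G$-equivariant sequence of rings mapping to $E$. For a closed subgroup $H$ we define
$$R_H=\colim_jR_{HU_j},\qquad R_{HU_j}=R_{U_j}^{h(HU_j/U_j)},$$
with the colimit taken in $\C$. By (F4), $L_KR_H\simeq E^{hH}$.

\subsection{An orientation of $R_U$}

For the rest of this section, $U=U_{m+1}$ and $R=R_U$. The exact relation between this level and $N=p^{m+1}-1$ is what the whole argument depends on.

\begin{Proposition}\label{orient}
There is a unital map $\rho\colon X(N)\to R\otimes D$.
\end{Proposition}
\begin{proof}
The group $U$ acts trivially on $K_0X$, because its elements are congruent to $x$ modulo $x^{N+1}$. Choose $f\in K_0X$ which maps to a primitive idempotent of $\Sigma$. The function $\varepsilon(g)=gf$ is a $\G$-invariant element of
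$$\Map(\G/U,K_0X)=E_0(R\otimes X)/\m.$$
A power of $\m$ annihilates $E_*M$. So a high $p$-power of any lift of $\varepsilon$ to $E_0(R\otimes X)$ has invariant image in $E_0(R\otimes X\otimes M)$. By Corollary \ref{power}, a further power is the Hurewicz image of a class $\widetilde\varepsilon\in\pi_0(R\otimes X\otimes M)$.

This class acts on the compact object $R\otimes Y\otimes M$. By Lemma \ref{Y}, the $K$-homology of that object is
$$\Map(\G/U,\Sigma)\otimes K_*(V\wedge V\wedge M).$$
On it, $\widetilde\varepsilon$ acts as the idempotent which, at each $g$, projects $\Sigma$ to one of its factors $\F_{p^2}$. By (F1), $\widetilde\varepsilon^{\,2}-\widetilde\varepsilon$ acts nilpotently on $R\otimes Y\otimes M$. So a polynomial in $\widetilde\varepsilon$ is an idempotent self-map with the same effect on $K$-homology. Let $Y'$ be its image. The composite
$$R\otimes V\otimes V\otimes M\to R\otimes Y\otimes M\to Y'$$
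is a $K$-equivalence of compact objects, hence an equivalence. We obtain the unital map
$$X\to R\otimes Y\otimes M\to Y'\simeq R\otimes V\otimes V\otimes M\to R\otimes D.\qedhere$$
\end{proof}

\begin{Corollary}\label{stalk}
If $W\in\C$ is $K$-acyclic, then $\colim_j\pi_*(R_{U_j}\otimes D\otimes W)=0$.
\end{Corollary}
\begin{proof}
Put $W'=R_{\{1\}}\otimes D\otimes W$. It is a module over $R_{\{1\}}\otimes D$, and this ring receives a unital map from every $X(N')$. So $W'\to X(N')\wedge W'$ is split injective for all $N'$. Hence $\pi_*W'$ injects into $MU_*W'$, which vanishes by (F2).
\end{proof}

The map $R\to E$ induces a $\G$-equivariant ring homomorphism $\pi_*(R\otimes D)\to E_*D$. It is the Hurewicz map followed by evaluation at $1\in\G/U$, and it has the same kernel as the Hurewicz map. Evaluation at $1$ likewise sends $e$-invariants to classes in $\H^1(U,E_*D)$.

\begin{Corollary}\label{inv}
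There are $\G/U$-invariant classes $\overline h_1,\overline h_2,\overline h_3\in\pi_*(R\otimes D)$ with trivial Hurewicz image. Up to signs and powers of $u$, their $e$-invariants in $\H^1(U,E_*D)$ are
$$a,\qquad a^p,\qquad b+s^qa-sa^p.$$
\end{Corollary}
\begin{proof}
Let $\overline h_i$ be the image of $h_i$ under
$$T_m\wedge T_1\wedge V\to(R\otimes D)\otimes D\to R\otimes D,$$
where the first map is $\rho$ on $T_m$. Apply $\rho$ to both copies of $T_m$ in Proposition \ref{three}(i), and multiply the three copies of $D$. Since $\rho$ is unital, the two images of $\overline h_i$ in
$$\pi_*(R\otimes R\otimes D)=\prod_{\G/U}\pi_*(R\otimes D)$$
agree. This says that $\overline h_i$ is invariant. The $e$-invariants follow from Proposition \ref{three}(ii) by naturality.
\end{proof}

\section{The homotopy fixed point spectral sequence for $R_H$}\label{S5}

\subsection{Preliminaries on the cohomology of finite quotients}

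Let $H\subset\G$ be closed and of infinite index. Its Lie algebra $\mathfrak h\subset\mathcal O[1/p]$ has dimension $d\leq3$. Choose $c\geq4$ so large that
\begin{itemize}
\item $U_c$ acts trivially on $E_*D$, and
\item the logarithm maps $H\cap U_j$ onto $\mathfrak h_j=\mathfrak h\cap\Pi^j\mathcal O$ for all $j\geq c$.
\end{itemize}
Put $H_0=H\cap U_c$.

We have $\mathfrak h_{j+2}=p\,\mathfrak h_j$. So the dimension of $\mathfrak h_j/\mathfrak h_{j+1}$ depends only on the parity of $j$, and the two values add up to $d$. \emph{Because $d\leq3$}, there are arbitrarily large $m$ with
\begin{equation}\label{parity}
\dim_{\F_p}\mathfrak h_{m+2}/\mathfrak h_{m+3}\leq1.
\end{equation}
Fix such an $m$, and put
$$U=U_{m+1},\qquad G=H_0/(H\cap U),\qquad L=(H\cap U_{m+1})/(H\cap U_{m+3})\cong\F_p^d.$$
The group $H_0/(H\cap U_{m+3})$ is a central extension of $G$ by $L$. A basis $\chi_1,\dots,\chi_d$ of $\Hom(L,\F_p)$ therefore transgresses to classes $\beta_1,\dots,\beta_d\in\H^2(G,\F_p)$.

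\begin{Lemma}\label{hsop}
The classes $\beta_1,\dots,\beta_d$ are linearly independent. If they act nilpotently on an object $P$ of the derived category of $\F_p[G]$, then $P^{tG}=0$.
\end{Lemma}
\begin{proof}
Taking logarithms shows that every element of order $p$ of $G$ lies in the subgroup
$$Z=(H\cap U_{m-1})/(H\cap U_{m+1})\cong\F_p^d.$$
Over $Z$, the central extension is $\mathfrak h_{m-1}/p^2\mathfrak h_{m-1}\cong(\Z/p^2)^d$. So the $\beta_l$ restrict to the Bocksteins of a basis of $\H^1(Z,\F_p)$. These generate a polynomial algebra over which $\H^*(Z,\F_p)$ is finite and free.

Consider, as in \cite{BC94}, the tensor product $\Theta$ of the cones of the maps $\beta_l^n\colon\F_p\to\F_p[2n]$. It has finite dimensional cohomology over $Z$, so it is perfect over $\F_p[Z]$. By Chouinard's theorem \cite{Cho76}, it is perfect over $\F_p[G]$. For $n$ large, $P$ is a retract of a shift of $P\otimes\Theta$, whose Tate construction vanishes.
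\end{proof}

\subsection{The $d_2$-differentials}

Put $R=R_U$. By Corollary \ref{inv}, the classes $\overline h_i$ lie on the $0$-line of the homotopy fixed point spectral sequence for the action of $G$ on $R\otimes D$. Put
$$\beta_i'=d_2(\overline h_i)\in\H^2(G,\pi_*(R\otimes D)).$$

\begin{Proposition}\label{d2}
There is a subset $I\subset\{1,2,3\}$ of cardinality $d$ with the following property. For $i\in I$, the image of $\beta_i'$ in $\H^2(G,E_*D)$ is $\sum_l\lambda_{il}\beta_l$, where the $\lambda_{il}$ lie in the central subring generated by $K_*$ and $s$. The determinant of $(\lambda_{il})$ is a homogeneous unit of $K_*$.
\end{Proposition}
\begin{proof}
Regard $H_0$ as a discrete group acting on $\mathcal E=E\otimes D$, and put $H'=H\cap U$. Let $k$ be the degree of $\overline h_i$. Consider the $G$-equivariant maps
$$R\otimes D\longrightarrow\mathcal E^{hH'}\longleftarrow(\tau_{\geq k+1}\mathcal E)^{hH'}\longrightarrow(\Sigma^{k+1}E_{k+1}D)^{hH'}.$$
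The middle map is injective on $\pi_k$ and bijective on $\pi_{k+1}$. The image of $\overline h_i$ lifts along it, because $\overline h_i$ has trivial Hurewicz image. The lift maps to $e(\overline h_i)\in\H^1(H',E_{k+1}D)$, up to sign.

The homotopy fixed point spectral sequence of the last term is the Lyndon-Hochschild-Serre spectral sequence of $H'\to H_0\to G$. By naturality, the image of $\beta_i'$ is, up to sign, the transgression of $e(\overline h_i)$. Thus the $\lambda_{il}$ are the coordinates of the homomorphisms in Corollary \ref{inv} with respect to the basis $\chi_l$.

Let $L_0$ be the kernel of $a\colon L\to\F_{p^2}$, and let $r\leq2$ be the dimension of $L/L_0$. The first $r$ of the functions $a,a^p$ form a basis of $\Hom(L/L_0,\F_{p^2})$. We put these $r$ indices in $I$. By (\ref{parity}), $L_0$ has dimension at most one, and $b$ is injective on it. If $L_0\neq0$, we also put $3$ in $I$. The terms $s^qa-sa^p$ in the third row are combinations of the earlier rows, so they do not change the determinant. Without them, the rows form a basis of $\Hom(L,\F_{p^2})$.
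\end{proof}

\subsection{A uniform vanishing line}

\begin{Theorem}\label{line}
Let $W\in\C$, and put $\mathcal M=R\otimes D^{\otimes3}\otimes W$. For every $k$, the map
$$\pi_k(\tau_{\geq k+4}\mathcal M)^{hG}\to\pi_k\mathcal M^{hG}$$
is zero.
\end{Theorem}
\begin{proof}
\textbf{A Koszul object.} The Whitehead tower $\mathcal R=\tau_{\geq*}(R\otimes D)$ is a filtered $\mathbb E_1$-ring with an action of $G$. Write $\tau$ for the structure maps of a filtered spectrum. If $\overline h_i$ has degree $k_i$, it is a class in $\pi_{k_i}(\mathcal R^{k_i}/\mathcal R^{k_i+1})^{hG}$. Its boundary
$$\widetilde\beta_i\in\pi_{k_i-1}(\mathcal R^{k_i+1})^{hG}$$
has leading term $\beta_i'$ and satisfies $\tau\widetilde\beta_i=0$. We regard $\widetilde\beta_i$ as an equivariant self-map of the right $\mathcal R$-module $\mathcal R$.

Since $R$ is an $\mathbb E_\infty$-ring, $\tau_{\geq*}\mathcal M$ is a left module over $\mathcal R\wedge\mathcal R\wedge\mathcal R$, with the $i$-th factor acting through the $i$-th copy of $D$. The maps $\widetilde\beta_i$, for $i\in I$, thus give a commutative cube of self-maps of $\tau_{\geq*}\mathcal M$. Taking their cofibers one at a time, we obtain filtered $G$-spectra
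$$\tau_{\geq*}\mathcal M=\mathcal K_0\to\mathcal K_1\to\dots\to\mathcal K_d.$$
The associated graded of $\mathcal K_d$ is the Koszul object $\mathrm{Kos}(\pi_*\mathcal M)$ of the classes $\beta_i'$.

\textbf{Its Tate construction vanishes.} The image of $\pi_*(R\otimes D)$ in $E_*D$ is an $\F_p$-vector space with trivial action of $G$. So $\H^2$ of this image injects into $\H^2(G,E_*D)$. The $\beta_l$ are linearly independent, and hence the $\lambda_{il}$ lie in that image. Fix cocycles representing the $\beta_l$. After changing it by a coboundary, we may assume that a cocycle representing $\beta_i'$ maps exactly to the cocycle $\sum_l\lambda_{il}\beta_l$.

Let $\Lambda\subset\pi_*(R\otimes D^{\otimes3})$ be the graded subring generated by the $G$-translates of the following finitely many elements:
\begin{itemize}
\item the values of these cocycles, the $i$-th being placed in the $i$-th copy of $D$;
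\item lifts of the $\lambda_{il}$, placed in the same way;
\item lifts of $v_2^{n}$ and $v_2^{-n}$ for some $n>0$, which exist by Corollary \ref{power} applied to $M$.
\end{itemize}
Its image $\overline\Lambda$ in $E_*(D^{\otimes3})$ is a finitely generated commutative $\F_p$-algebra with trivial action of $G$. Some power of $\det(\lambda_{il})$ is a power of $v_2^{\pm n}$, so the matrix $(\lambda_{il})$ is invertible over $\overline\Lambda$.

The ring $\overline\Lambda$ is finitely presented as an associative ring. So the kernel $\mathfrak n$ of $\Lambda\to\overline\Lambda$ is finitely generated as a two-sided ideal. By (F3), it is nilpotent.

The functor $\mathrm{Kos}$ is defined on graded $G$-equivariant $\Lambda$-modules, and it takes short exact sequences to cofiber sequences. Filter $\pi_*\mathcal M$ by the powers of $\mathfrak n$, and let $\mathcal N$ be one of the finitely many quotients. Then $\mathcal N$ is a $\overline\Lambda$-module. The object $\mathrm{Kos}(\mathcal N)$ is its Koszul object for the central classes $\sum_l\lambda_{il}\beta_l$, so these classes act nilpotently on it. By invertibility of the matrix, so do the $\beta_l$. Lemma \ref{hsop} gives $\mathrm{Kos}(\mathcal N)^{tG}=0$.

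Hence the filtered spectrum $\mathcal K_d^{tG}$ has trivial associated graded. It is also complete, because the connectivity of the stages of $\mathcal K_d$ tends to infinity. Therefore $\mathcal K_d^{tG}=0$.

\textbf{Conclusion.} Suppose that $\tau^n$ annihilates $\pi_*\mathcal K_l^{tG}$. Then for $x\in\pi_*\mathcal K_{l-1}^{tG}$, the class $\tau^nx$ is in the image of one of the maps $\widetilde\beta_i$. Thus $\tau^{n+1}x=0$. By descending induction, $\tau^3$ annihilates $\pi_*\mathcal K_0^{tG}$.

Now take a class in $\pi_k(\tau_{\geq k+4}\mathcal M)^{hG}$. Its image in $\pi_k(\tau_{\geq k+1}\mathcal M)^{hG}$ maps to zero in the Tate construction. So this image comes from $\pi_k(\tau_{\geq k+1}\mathcal M)_{hG}$, which is zero.
\end{proof}

\begin{Remark}
For an open subgroup, the argument would need the fourth function $b^p$. The corresponding cochain $t_{m+2}^p$ lies far outside the range of Lemma \ref{range}. At height two and odd $p$, this is the class on which \cite{MRS01} predicts a differential $d_{2p}$.
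\end{Remark}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Let $H$ have infinite index, and let $W\in\C$ be $K$-acyclic. For each large $m$ satisfying (\ref{parity}), write $G_m$ for the group $G$ above, and put $\mathcal M_m=R_{U_{m+1}}\otimes D^{\otimes3}\otimes W$. By (F4),
$$\pi_k(R_{H_0}\otimes D^{\otimes3}\otimes W)=\colim_m\pi_k\mathcal M_m^{hG_m}.$$
By Corollary \ref{stalk}, $\colim_m\pi_*\mathcal M_m=0$. A cocycle on a finite group has finitely many values, so $\colim_m\H^\sigma(G_m,\pi_*\mathcal M_m)=0$ for all $\sigma$.

Any class in $\pi_k\mathcal M_m^{hG_m}$ lifts to $(\tau_{\geq k}\mathcal M_m)^{hG_m}$. The obstruction to lifting it from $\tau_{\geq k+\sigma}$ to $\tau_{\geq k+\sigma+1}$ lies in $\H^\sigma(G_m,\pi_{k+\sigma}\mathcal M_m)$, and so it dies after increasing $m$. After four such steps the class is zero, by Theorem \ref{line}.

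Thus $R_{H_0}\otimes D^{\otimes3}\otimes W=0$, and $R_{H_0}\otimes W=0$ by Theorem \ref{desc}. Using (F4) again,
$$R_H\otimes W\simeq(R_{H_0}\otimes W)^{hH/H_0}=0.$$
If $\mathcal N$ is an $R_H$-module, the fiber $W$ of $\mathcal N\to L_K\mathcal N$ is a $K$-acyclic $R_H$-module. It is a retract of $R_H\otimes W=0$. So $\mathcal N$ is $K$-local. In particular, $R_H\simeq L_KR_H\simeq E^{hH}$.

Conversely, let $H$ be open. Then $R_H$ is faithful. If it were $K$-local, then $R_H\otimes W$ would vanish for every $K$-acyclic $W$, by (F2). Every object of $\C$ would then be $K$-local, contradicting Theorem \ref{BHLS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cyc}]
By \cite{CSY24}, there is a character $\chi\colon\G\to\Z_p^\times$, equal to the reduced norm on $\mathcal O^\times$, such that $L_KS_{T(2)}[\omega_{p^k}]$ is the Galois extension defined by $\chi$ modulo $p^k$. The last assertion of Theorem \ref{lift} then identifies $S_{T(2)}[\omega_{p^\infty}]$ with $R_H$ for $H=\ker\chi$. This subgroup has infinite index, so $R_H\simeq E^{hH}$.

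We have just shown that $K$-acyclic objects are $R_H$-acyclic. The converse holds because $E$ is an $R_H$-algebra. So the two localisations of $\C$ coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fib}]
Let $\G\to\Z_p$ be the composite of $\chi$ with a projection $\Z_p^\times\to\Z_p$. Let $\G^1$ be its kernel, and let $R_k$ be the $\Z/p^k$-Galois extension of $\one$ which it defines. Let $\lambda_k$ be the standard complex character of $\Z/p^k$. The object
$$P_k=(R_k\otimes S^{-\lambda_k})^{h\Z/p^k}$$
is invertible, by Galois descent. The group $\Z/p^k$ acts freely on the unit circle of $\lambda_k$, with quotient $B\Z$. Hence the Euler class $P_k\to\one$ has cofiber $R_k^{h\Z}$.

Homotopy fixed points for $\Z$ commute with colimits. So, by Theorem \ref{main} and \cite{DH04},
$$\colim_kR_k^{h\Z}\simeq R_{\G^1}^{h\Z}\simeq(E^{h\G^1})^{h\Z}\simeq L_KS^0.\qedhere$$
\end{proof}

We return to the prime $2$. The theory $E_C$ of \cite{Pha18} comes from the supersingular curve $C$ over $\F_4$. It is the twist of $E$ by the central element $-1$, because Frobenius acts as $-2$ on $C$ and as $2$ on the Honda law. So $E_C^{hH}\simeq E^{hH}$ whenever $H\subset\mathcal O^\times$ contains $-1$. Theorems \ref{main} and \ref{fib} give the following.

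\begin{Corollary}\label{A1}
Let $p=2$, and let $H$ be $G_{24}$, $C_6$ or $\mathbb S^1_C$. For each version of $A_1$,
$$\colim_j\pi_*(R_{HU_j}\wedge v_2^{-1}A_1)\cong\pi_*(E_C^{hH}\wedge A_1).$$
A class in $v_2^{-1}\pi_*A_1$ maps to zero in $\pi_*L_KA_1$ if and only if it is in the image of the Euler class $\pi_*(P_k\otimes A_1)\to v_2^{-1}\pi_*A_1$ for some $k$.
\end{Corollary}

Finally, we record an application to algebraic $K$-theory, which we denote by $\mathbf K$.

\begin{Corollary}\label{Kth}
Let $B$ be an $\mathbb E_1$-algebra over $S_{K(1)}[\omega_{p^\infty}]$, which for odd $p$ is $KU_p$. Then $L_{T(2)}\mathbf K(B)\to L_{K(2)}\mathbf K(B)$ is an equivalence.
\end{Corollary}
\begin{proof}
The cyclotomic redshift theorem of \cite{BMCSY25} gives
$$L_{T(2)}\mathbf K(S_{K(1)}[\omega_{p^\infty}])\simeq L_{T(2)}\mathbf K(S_{K(1)})\otimes S_{T(2)}[\omega_{p^\infty}].$$
This ring is $K(2)$-local by Theorem \ref{main}, and $L_{T(2)}\mathbf K(B)$ is a module over it. Apply (F2).
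\end{proof}

\end{document}
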